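# Measure equivalence rigidity for lattices on exotic Euclidean buildings

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a countable group is measure equivalent to a lattice on an irreducible two-dimensional Euclidean building if and only if it is itself a lattice on the same building. The building need not come from an algebraic group, and the lattice need not be uniform. As a consequence, there are infinite finitely presented simple Kazhdan groups that are superrigid for measure equivalence and for orbit equivalence.

## 1. Introduction

A *building* will mean a thick, locally finite building of type $\tilde A_2$, $\tilde C_2$ or $\tilde G_2$. Its triangles are called *alcoves*. A *lattice on $X$* is a countable group $\Gamma$ acting simplicially on $X$, with finite alcove stabilizers, such that
$$\operatorname{vol}(\Gamma\backslash X)=\sum_{a\in\Gamma\backslash\{\text{alcoves}\}}|\Gamma_a|^{-1}<\infty .$$
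A *coupling* of countable groups $\Gamma,\Lambda$ is a nonzero standard measure space $(\Omega,\mu)$ with a measure-preserving action of $\Gamma\times\Lambda$, for which each factor has a fundamental domain of finite measure. The groups are *measure equivalent* if they have a coupling.

### Previous results

Zimmer [Z1] proved that measure equivalent lattices in higher rank simple Lie groups have locally isomorphic ambient groups. Furman [F1, F2] determined all groups measure equivalent to such a lattice. These proofs rest on cocycle superrigidity for algebraic groups.

Irreducible Euclidean buildings of dimension at least three are algebraic, but in dimension two there are *exotic* buildings with lattices. Algebraic superrigidity is unavailable for them. Indeed, uniform lattices on exotic $\tilde A_2$-buildings have no linear representation with infinite image (Bader–Caprace–Lécureux [BCL]). The strongest related results for exotic lattices are:

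- quasi-isometric rigidity (Kleiner–Leeb [KL], Kramer–Weiss [KW]);
- the normal subgroup theorem for uniform lattices (Bader–Furman–Lécureux [BFL], Lécureux–Witzel [LW]);
- rigidity of cocycles into groups with negative curvature features (Derimay [D]).

None of these treats measure equivalence between building lattices. To my knowledge, it had not even been excluded that all exotic lattices are measure equivalent to one another.

### New results

Let $\operatorname{Isom}(X,Y)$ denote the space of simplicial isomorphisms $X\to Y$.

**Theorem A.** *Let $\Gamma,\Lambda$ be lattices on buildings $X,Y$, and let $\Omega$ be a coupling of $\Gamma$ and $\Lambda$. There is a measurable map $\Phi:\Omega\to\operatorname{Isom}(X,Y)$, unique up to null sets, such that*
$$\Phi((\gamma,\lambda)\omega)=\lambda\,\Phi(\omega)\,\gamma^{-1}.$$

**Corollary B.** *Let $\Gamma$ be a lattice on a building $X$.*

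1. *A lattice on a building $Y$ is measure equivalent to $\Gamma$ if and only if $Y\cong X$.*
2. *An arbitrary countable group is measure equivalent to $\Gamma$ if and only if it acts on $X$ as a lattice.*

**Corollary C.** *Suppose that $\operatorname{Aut}(X)$ is discrete and that $\Gamma\le\operatorname{Aut}(X)$ is a lattice on $X$.*

1. *Every countable group measure equivalent to $\Gamma$ is, modulo a finite normal subgroup, a finite index subgroup of $\operatorname{Aut}(X)$.*
2. *If a free ergodic probability-preserving action of $\Gamma$ is stably orbit equivalent to such an action of any countable group, then the two actions are virtually conjugate.*

Titz Mite and Witzel [TW] constructed five pairwise non-isomorphic $\tilde C_2$-buildings with discrete automorphism groups. By [TW, LW], each carries a finitely presented simple uniform lattice with property (T). Corollary C applies to these five simple groups, and by Corollary B no two of them are measure equivalent.

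### Method

A coupling defines a measured groupoid $\Gamma\ltimes(\Lambda\backslash\Omega)$ with a representation in $\Lambda$. Our starting point is the idea of Sarti and Savini [SS], extending Bader–Furman [BF2]. The product of the unit space with a boundary of $\Gamma$ is a boundary of the groupoid: it is amenable and relatively isometrically ergodic. For Zariski dense representations in algebraic groups, these two properties give a map to the flag variety with Zariski dense slices.

We carry out this scheme with no algebraic group. The slices have full support (§4). Relative ergodicity and a cross-ratio computation replace the algebraic hull, and show that apartments go to apartments (§5). We then turn this almost everywhere defined map into an isomorphism (§§6–7).

We also use the Weyl group action on pairs of boundary points [BF1], the prouniform measures of [BFL], and projectivity groups as in [Le, KW, BCL]. Versions of the facts in §3, and the boundary property for $\Gamma$ itself, appear in [BCL, BFL, D, LW]. We prove the forms we need.

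## 2. Buildings

We give $X$ its CAT(0) metric and its complete system of apartments. Facts (B1)–(B4) are standard; see [AB, KL, We].

**(B1) The polygon at infinity.** The boundary $\partial X$ is a thick generalized $n$-gon, with $n=n_X\in\{3,4,6\}$. Its edges are called *chambers* and form a set $B=B_X$. The Weyl distance $\delta$ takes values in the dihedral group $W=W_X$ of order $2n$, with word length $|\cdot|$ and longest element $w_0$. Any alcove and any chamber lie in a common apartment. Two sectors pointing to the same chamber share a subsector.

Opposite chambers $b,b'$ lie at infinity in a unique apartment $A(b,b')$. Let $b_w$ be the chamber of this apartment with $\delta(b,b_w)=w$. Then $W$ acts on opposite pairs by $(b,b')w=(b_w,b_{ww_0})$.

Write $\xi_b$ for the midpoint of $b$. If a geodesic line joins $\xi_b$ to $\xi_{b'}$, then $b,b'$ are opposite and the line lies in $A(b,b')$.

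**(B2) Topology.** For $p\in X$ put $d_p(b,c)=e^{-r}$, where $r$ is the length of $[p,\xi_b)\cap[p,\xi_c)$. These ultrametrics all define the same compact topology on $B$. The two vertices of a chamber depend continuously on it, for the cone topology on $\partial X$.

A limit of galleries is a possibly stammering gallery of the same type. Hence opposition is an open condition, and
$$c_j\to c,\quad \delta(b,c_j)=w\ \text{ for all } j\quad\Longrightarrow\quad \delta(b,c)=w\ \text{ or }\ |\delta(b,c)|<|w|. \tag{1}$$

**(B3) Apartments through an alcove.** Fix an interior point $p$ of an alcove $a$, and a direction $e$ at $p$ parallel to the bisector of a sector. Let $O_a^\pm$ be the set of $b$ such that $[p,\xi_b)$ starts in direction $\pm e$. These sets are open and nonempty. By (B1), every pair in $O_a^+\times O_a^-$ is opposite, and the apartments of these pairs are exactly those containing $a$.

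**(B4) Panel trees.** For a vertex $v$ of $\partial X$, the strong asymptote classes of rays to $v$ form a locally finite simplicial tree $T_v$ with valencies at least three. There is a natural projection $\operatorname{pr}_v:X\to T_v$. The space of ends $\partial T_v$ is homeomorphic to the set of chambers containing $v$, and we identify the two.

If $v,v'$ are opposite, the union $X(v,v')$ of the lines joining them splits as $T_v\times\mathbb R$, with first projection $\operatorname{pr}_v$. The apartments having $v,v'$ at infinity are the sets $(\text{line})\times\mathbb R$. The splitting gives an isometry $[v,v']:T_v\to T_{v'}$, called a *perspectivity*. On ends, it sends the first edge of each path of length $n$ from $v$ to $v'$ to the last edge.

If $\{u,v\}$ is a chamber of $\partial A$, then $\operatorname{pr}_u$ and $\operatorname{pr}_v$ map $A$ onto lines, and together they are affine coordinates on $A$.

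**(B5) Knarr's theorem** ([Kn]; see [VM, §1.5]). The compositions of perspectivities that begin and end at $v$ form a group acting 2-transitively on $\partial T_v$.

**Lemma 2.1.** *Fix $o\in X$ and $0<\varepsilon<1$. For every $p\in X$, one of the finitely many closed $d_o$-balls of radius $\varepsilon$ has $d_p$-diameter at most $\varepsilon$.*

*Proof.* Choose an apartment $A(b,b')$ containing $o$ and $p$, with $p$ in the cone from $o$ over $b'$. Write $\varepsilon=e^{-r}$, and let $o_r$ be the point of $[o,\xi_b)$ at distance $r$ from $o$.

Suppose $d_o(b,c)\le\varepsilon$. Then $[o,\xi_c)\cup[o,\xi_{b'})$ is a line. So $A(c,b')$ exists and contains $o_r$, and hence contains the cone from $o_r$ over $b'$. This cone contains the initial segment of length $r$ of $[p,\xi_b)$. That segment is parallel to $[o,o_r]$, so it is also initial in $[p,\xi_c)$. Thus $d_p(b,c)\le\varepsilon$. ∎

## 3. Measures

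### Random galleries

Fix a special vertex $x_0\in X$. Let $\nu_v$ be the visual measure on $\partial T_v$, that is, the exit law of non-backtracking random walk from $\operatorname{pr}_v(x_0)$. It is non-atomic and has full support. Its class does not depend on the base point, so perspectivities respect these classes.

A *random gallery* $c_0,c_1,\dots$ from $c_0$ is defined as follows. Fix a vertex $v_1$ of $c_0$. Inductively choose $c_i$ with law $\nu_{v_i}$, and let $v_{i+1}$ be its other vertex. Almost surely $c_n$ is opposite $c_0$.

**Lemma 3.1.** *The measure class of the law of $c_n$ does not depend on $c_0$ or $v_1$.*

*Proof.* For $0\le i\le n$, take $i$ random steps from $c_0$ in one direction and $n-i$ in the other. The gallery $c_{i-n},\dots,c_i$ lies in a unique apartment. Let $\eta_i$ be the law of this apartment.

For both $\eta_i$ and $\eta_{i+1}$ we may first choose $c_{i+1-n},\dots,c_i$, a path between opposite vertices $v,v'$. We then complete the apartment by a random chamber at $v$ in one case, and at $v'$ in the other. The two completions correspond under $[v,v']$, so $\eta_i\sim\eta_{i+1}$. Thus $\eta_0\sim\eta_n$, which is independence of $v_1$.

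Adjacent starting chambers give the same law if $v_1$ is their common vertex. Since $\partial X$ is connected, the lemma follows. ∎

Fix a probability measure $\nu=\nu_X$ in this class. It is quasi-invariant under $\operatorname{Aut}(X)$. For *every* $b$, almost every chamber is opposite $b$. We give the vertices of each type the image measure, written $dv$. The last step of a random gallery can be of either type, so for each type
$$\nu\sim\int\nu_v\,dv. \tag{2}$$

Describe an opposite pair $(b,b')$ by $(v,v',c,c')$, where $v$ is the vertex of $b$ of a given type, $v'$ is the vertex of $b'$ opposite $v$, $c=b$, and $c'=[v',v]b'$. By (2),
$$\nu\otimes\nu\sim dv\,dv'\,d\nu_v(c)\,d\nu_v(c'). \tag{3}$$
The corresponding generator of $W$ interchanges $c$ and $c'$. Hence **$W$ preserves the class of $\nu\otimes\nu$**. The phrase "almost every apartment" refers to this class.

### Marked apartments

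Let $\Sigma$ be the model apartment, with affine Weyl group $W_{\rm aff}$. Let $\mathcal F=\mathcal F_X$ be the space of type-preserving isomorphisms from $\Sigma$ onto apartments of $X$, with the topology of pointwise convergence. A *region* is a nonempty convex union of alcoves of $\Sigma$. A *chart* on a region is the restriction of an element of $\mathcal F$.

The number of alcoves at an edge of $X$ depends only on the type of the edge, and it is constant along walls. For a wall $M$ of $\Sigma$, call this number $q_M+1$.

Suppose that a region $K'\supset K$ is crossed by exactly one wall $M$ that does not cross the region $K$. Then $K'$ is the combinatorial convex hull of $K$ and an alcove $a$ adjacent, across $M$, to an alcove $a'\subset K$. A chart $\kappa$ on $K$ has exactly $q_M$ extensions to $K'$. Indeed, sending $a$ to any alcove other than $\kappa(a')$ at the relevant edge preserves Weyl distances. Such a map extends to $\Sigma$ by [AB, Theorem 5.73], and the extension is unique on the convex hull.

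By induction, if finitely many additional walls $M$ cross $K'$, there are $\prod q_M$ extensions. Making these equally likely, for all such $K'$, defines a probability measure $m_\kappa$ on $\{\iota\in\mathcal F:\iota|_K=\kappa\}$.

Fix an alcove $a_0\subset\Sigma$ and put $m=\sum_\kappa m_\kappa$, summing over charts on $a_0$. For every chart $\kappa$ on a bounded region $K$,
$$m\{\iota:\iota|_K=\kappa\}=\prod_{M\text{ crosses }K}q_M^{-1}.$$
This holds by definition if $K\supset a_0$, and in general by summing over extensions. So $m$ has full support, and is invariant under type-preserving automorphisms of $X$ and under precomposition by $W_{\rm aff}$.

Moreover, $m_{\iota|_K}$ is the conditional law of $\iota$ given $\iota|_K$. For bounded $K$ this follows from the formula. For unbounded $K$, exhaust $K$ by bounded regions: the finite set of additional walls needed to reach a given bounded set eventually stabilizes.

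Fix a sector $K_0\supset a_0$ with special tip. Let $C_-$ be its chamber at infinity and $C_+$ the opposite chamber, and write $\iota_\pm=\iota(C_\pm)$. Fix a translation $\tau\in W_{\rm aff}$ pointing into the interior of $C_+$, and put $K_j=\tau^jK_0$ for $j\in\mathbb Z$. Define
$$O_j(\iota)=\{b\text{ opposite }\iota_-:\ \iota(K_j)\subset A(b,\iota_-)\}.$$
As $j\to+\infty$, the sectors $K_j$ exhaust $\Sigma$. As $j\to-\infty$, the sets $O_j(\iota)$ exhaust the chambers opposite $\iota_-$.

**Lemma 3.2.** *If $\iota'$ has law $m_{\iota|_{K_j}}$, then the law of $\iota'_+$ is equivalent to $\nu|_{O_j(\iota)}$. The map $\iota\mapsto(\iota_+,\iota_-)$ sends the class of $m$ to that of $\nu\otimes\nu$. In particular, $\nu$ has full support.*

*Proof.* Let $S_0=K_j,S_1,\dots,S_n$ be consecutive sectors with a common tip, and let $x$ be the image of this tip under $\iota$. Let $c_i$ be the chamber at infinity of $\iota'(S_i)$, and let $v_i=c_{i-1}\cap c_i$.

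Pass from $S_0\cup\dots\cup S_{i-1}$ to the convex hull of $S_0\cup\dots\cup S_i$. The additional walls are the wall containing $S_{i-1}\cap S_i$ and its parallels on the side of $S_i$. Extending a chart across these walls one at a time amounts to choosing the successive edges of a ray in $T_{v_i}$ that leaves $\operatorname{pr}_{v_i}(x)$ away from $c_{i-1}$. So, given the earlier steps, the law of $c_i$ is equivalent to $\nu_{v_i}$ restricted to the ends of such rays.

Thus $(c_i)$ has the measure class of a random gallery, restricted to the galleries that arise from extensions of $\iota|_{K_j}$. These are exactly the galleries ending in $O_j(\iota)$. This proves the first assertion.

Let $j\to-\infty$. For Borel $N\subset B\times B$, we see that the preimage of $N$ is $m$-null if and only if $\nu\{b:(b,\iota_-)\in N\}=0$ for almost every $\iota$. Taking $N=N_0\times B$ shows that $\iota_+$ has class $\nu$. By $W_{\rm aff}$-invariance, so does $\iota_-$, and the second assertion follows. The third holds because $\iota\mapsto\iota_+$ is continuous and onto. ∎

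## 4. The boundary map

Let $\Gamma,\Lambda,X,Y,\Omega$ be as in Theorem A. Until the last paragraph of §7, assume that both groups preserve types. Put $G=\Gamma\times\Lambda$, acting on $X$ through $\Gamma$ and on $Y$ through $\Lambda$. All maps are measurable, and equivariance is meant almost everywhere.

Choose a fundamental domain $D\subset\Omega$ for $\Lambda$ and a set $R$ of representatives of the $\Gamma$-orbits of alcoves of $X$. The function
$$\chi(\omega,a)=1_D(\omega)1_R(a)/|\Gamma_a| \tag{4}$$
satisfies $\sum_{g\in G}\chi(g\omega,ga)=1$.

Integration against $\chi(\omega,\iota(a_0))\,d\mu\,dm$ defines a finite measure on the $G$-invariant subsets of $\Omega\times\mathcal F$, with the same null sets as $\mu\otimes m$. By unfolding, any nonnegative function whose $G$-translates sum to $1$ gives the same measure. So this measure is $\tau$-invariant. Poincaré recurrence gives, for every $G$-invariant function $h\ge0$,
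$$h(\omega,\iota)\le\limsup_{j\to+\infty}h(\omega,\iota\tau^j)\quad\text{a.e.} \tag{5}$$

The next lemma is the case of relative isometric ergodicity that we need; compare [SS, Theorem 1].

**Lemma 4.1.** *Let $u:\Omega\times B\times B\to\mathbb R$. If $u(\omega,b,b')-u(\omega,b,b'')$ is $G$-invariant, then $u$ is essentially independent of $b'$. In particular, $G$-invariant functions on $\Omega\times B\times B$ depend only on $\omega$.*

*Proof.* The function
$$h(\omega,\iota)=\int\min\{1,|u(\omega,\iota_-,\iota_+)-u(\omega,\iota_-,\iota'_+)|\}\,dm_{\iota|_{K_0}}(\iota')$$
is $G$-invariant. The value $h(\omega,\iota\tau^j)$ is the same integral with $K_j$ in place of $K_0$. By martingale convergence it tends to $0$ almost everywhere as $j\to+\infty$. So $h=0$ by (5), and hence $h(\omega,\iota\tau^j)=0$ almost everywhere for all $j$. Let $j\to-\infty$ and apply Lemma 3.2. For the last assertion, apply the first in each variable. ∎

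**Lemma 4.2.** *For every $\zeta\in\operatorname{Prob}(B_Y)$, the closure of $\Lambda\zeta$ contains all Dirac masses.*

*Proof.* By Fubini, for almost every $\iota\in\mathcal F_Y$, $\zeta$-almost every chamber is opposite $\iota_+$. By Poincaré recurrence on $\Lambda\backslash\mathcal F_Y$, for almost every $\iota$ there are $j_k\to+\infty$ and $\lambda_k\in\Lambda$ with $\lambda_k\iota\tau^{j_k}\to\iota$.

Let $y$ be opposite $\iota_+$. Choose $\iota'$ with $\iota'_-=y$ that agrees with $\iota$ on a sector pointing to $C_+$. On any bounded set, $\iota'\tau^j=\iota\tau^j$ for large $j$. Hence $\lambda_k\iota'\tau^{j_k}\to\iota$, and so $\lambda_ky\to\iota_-$. It follows that $\lambda_k\zeta\to\delta_{\iota_-}$. The chambers $\iota_-$ obtained in this way are dense. ∎

**Proposition 4.3.** *There is an essentially unique equivariant map $\varphi:\Omega\times B\to B_Y$. For almost every $\omega$, the slice $\varphi_\omega$ sends $\nu$ to a measure of full support, and sends almost every pair of chambers to an opposite pair.*

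*Proof. Step 1: there is an equivariant map to $\operatorname{Prob}(B_Y)$.* This is amenability of the boundary; compare [Lé]. Fix $\zeta_0\in\operatorname{Prob}(B_Y)$. The map
$$\zeta(\omega,a)=\sum_{g\in G}\chi(g^{-1}\omega,g^{-1}a)\,g\zeta_0$$
is equivariant. Let $Q_r(b)$ be the set of alcoves within distance $r$ of $x_0$ in the sector from $x_0$ to $b$. Then $|Q_r(b)|\asymp r^2$, while $|\gamma Q_r(b)\triangle Q_r(\gamma b)|=O(r)$ for fixed $\gamma$ and $b$. Average $\zeta(\omega,a)$ over $a\in Q_r(b)$. Any weak-\* limit point of these averages, in the dual of $L^1(\Omega\times B;C(B_Y))$, is an equivariant map $\Omega\times B\to\operatorname{Prob}(B_Y)$.

In Steps 2 and 3, $\varphi$ is *any* such equivariant map.

*Step 2: the essential range of $\varphi_\omega$ contains every Dirac mass.* The essential range is a nonempty closed subset of $\operatorname{Prob}(B_Y)$. It depends only on the image $z$ of $\omega$ in $Z=\Gamma\backslash\Omega$. Call it $E(z)$. Then $E(\lambda z)=\lambda E(z)$.

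Choose $\zeta_z\in E(z)$ measurably, and put $\bar\zeta=\int\zeta_z\,dz$, using the $\Lambda$-invariant probability measure on $Z$. Given $y\in B_Y$, Lemma 4.2 provides $\lambda_k$ with $\lambda_k\bar\zeta\to\delta_y$. The measures $\lambda_k\zeta_{\lambda_k^{-1}z}$ lie in $E(z)$ and have average $\lambda_k\bar\zeta$. So they converge to $\delta_y$ in probability, and $\delta_y\in E(z)$ almost surely. Apply this to a countable dense set of $y$.

*Step 3: $\varphi$ takes values in Dirac masses.* We adapt the proximality argument of Furstenberg and Margulis. Fix a vertex $o\in Y$ and $0<\varepsilon<1$. For a vertex $p\in Y$, call a measure *$p$-concentrated* if it gives mass greater than $1-\varepsilon$ to some closed $d_p$-ball of radius $\varepsilon$. The function
$$h(\omega,\iota)=\inf_p\ m_{\iota|_{K_0}}\{\iota':\ \varphi_\omega(\iota'_+)\text{ is $p$-concentrated}\}$$
is $G$-invariant. Let $U_1,\dots,U_l$ be the closed $d_o$-balls of radius $\varepsilon$. By Lemma 2.1,
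$$h(\omega,\iota\tau^j)\ge\min_i\ m_{\iota|_{K_j}}\{\iota':\ \varphi_\omega(\iota'_+)(U_i)>1-\varepsilon\}.$$
By Step 2 and Lemma 3.2, the right side is positive for $j$ sufficiently negative. Then (5) gives $\limsup_{j\to+\infty}h(\omega,\iota\tau^j)>0$ almost everywhere.

In particular, the conditional probability that $\varphi_\omega(\iota_+)$ is $o$-concentrated, given $\iota|_{K_j}$, does not tend to $0$. By Lévy's zero–one law, $\varphi_\omega(\iota_+)$ is $o$-concentrated almost everywhere. Letting $\varepsilon\to0$ shows that it is a Dirac mass.

*Step 4: conclusion.* We now have an equivariant map to $B_Y$. Step 3, applied to the average of two such maps, gives uniqueness. Step 2 gives full support. Finally, $\delta(\varphi_\omega b,\varphi_\omega b')$ depends only on $\omega$ by Lemma 4.1. It equals $w_0$, because the opposite pairs form a nonempty open set. ∎

We often omit $\omega$ from the notation.

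## 5. Apartments go to apartments

**Lemma 5.1.** *Let $\psi$ be either $\varphi:\Omega\times B\to B_Y$ or the projection $\Omega\times B\to B_X$. Let $\ell_{\omega,b,b'}$ be an equivariant family of real affine functions on the apartments $A(\psi b,\psi b')$. Then almost every $\ell_{\omega,b,b'}$ is constant.*

*Proof.* We work in the target building, with Busemann functions $\beta_v$ normalized at a base point. For a chamber $y$ and $i=1,2$, let $v_i(y)$ be its vertex of type $i$. Let $v_i'(y)$ be its vertex of the type opposite to $i$.

If $y,y'$ are opposite, then $\beta_{v_i(y)}+\beta_{v_i'(y')}$ is constant on $A(y,y')$. Call this constant $g_i(y,y')$. It is continuous in $(y,y')$, since by (B3) nearby pairs have apartments with a common point.

With $y=\psi b$ and $y'=\psi b'$, we can write uniquely
$$\ell=t_1\beta_{v_1(y)}+t_2\beta_{v_2(y)}+u=-t_1\beta_{v'_1(y')}-t_2\beta_{v'_2(y')}+u'\quad\text{on }A(y,y').$$
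The coefficients $t_i$ are $G$-invariant, so they depend only on $\omega$. A change of base point therefore changes $u$ by a function of $(\omega,b)$ alone. Hence $u(\omega,b,b')-u(\omega,b,b'')$ is $G$-invariant, and $u=u(\omega,b)$ by Lemma 4.1. Likewise $u'=u'(\omega,b')$.

Fix a typical $\omega$ and put $g=t_1g_1+t_2g_2$. Then $g(\psi b,\psi b')=u'(b')-u(b)$ almost everywhere. By continuity and full support,
$$g(y_1,y_1')+g(y_2,y_2')-g(y_1,y_2')-g(y_2,y_1')=0 \tag{6}$$
for *all* quadruples in which each $y_i$ is opposite each $y'_j$.

Take opposite vertices $v,v'$ with $v$ of type 1, and four distinct ends of $T_v$. Regard two of them as chambers $y_1,y_2$ at $v$, and the other two as chambers $y'_1,y'_2$ at $v'$. The terms $g_1$ cancel in (6). At a point $(x,r)\in T_v\times\mathbb R$, up to additive constants,
$$\beta_{v_2(y)}=\sin(\pi/n)\,\beta_y(x)-r\cos(\pi/n),\qquad \beta_{v'_2(y')}=\sin(\pi/n)\,\beta_{y'}(x)+r\cos(\pi/n),$$
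where $\beta_y,\beta_{y'}$ are Busemann functions of the tree. In terms of Gromov products in $T_v$, equation (6) becomes
$$t_2\big[(y_1|y_1')+(y_2|y_2')-(y_1|y_2')-(y_2|y_1')\big]=0 .$$
Choose $y_1,y_1'$ on one side of an edge and $y_2,y_2'$ on the other. The bracket is then positive, so $t_2=0$. Exchanging the types gives $t_1=0$. ∎

**Lemma 5.2.** *If $\theta:\Omega\times B\times B\to B_Y$ is equivariant, then $\theta(\omega,b,b')$ is almost always a chamber of $\partial A(\varphi b,\varphi b')$.*

*Proof.* Restrict a Busemann function of the midpoint $\xi_\theta$ to $A(\varphi b,\varphi b')$. The restriction is convex. On each alcove it is affine by (B1), and its gradient is one of the $2n$ unit vectors that bisect sectors. It is therefore the maximum of finitely many affine pieces with distinct gradients.

The possible gradients are labelled equivariantly by $W_Y$, using the Weyl distance from $\varphi b$. Fix an ordering of $W_Y$. Let $\ell$ be the difference of the first two pieces, or $0$ if there is only one piece. This does not depend on the normalization of the Busemann function, so it is equivariant.

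By Lemma 5.1 there is only one piece. The Busemann function thus decreases at unit speed along a ray of the apartment, and that ray ends at $\xi_\theta$. ∎

**Proposition 5.3.** *We have $n_X=n_Y$. For almost every $\omega$ there is an isomorphism of Coxeter systems $\sigma:W_X\to W_Y$ with the following property. For almost every $(b,b')$ and all $w$, $\varphi(b_w)$ is the chamber of $\partial A(\varphi b,\varphi b')$ at Weyl distance $\sigma(w)$ from $\varphi b$.*

*Proof.* By Lemma 5.2, all the chambers $\varphi(b_w)$ lie in this apartment. By Lemma 4.1, $\sigma(w)=\delta(\varphi b,\varphi b_w)$ depends only on $\omega$ and $w$. Since $W_X$ preserves the measure class, also $\delta(\varphi b_{w'},\varphi b_{w'w})=\sigma(w)$. Weyl distances multiply within an apartment, so $\sigma$ is a homomorphism. It sends the longest element to the longest element.

Let $s$ be a generator with $|ws|>|w|$, and let $v=b_w\cap b_{ws}$. By Lemma 3.1, the conditional law of $b_{ws}$ given $(b,b_w)$ is equivalent to $\nu_v$. Hence $\delta(\varphi b,\varphi c)=\sigma(ws)$ for $\nu_v$-almost every $c$. By (2), $\varphi(b_w)$ almost surely lies in the support of $\varphi_*\nu_v$. Now (1) gives
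$$\sigma(w)=\sigma(ws)\quad\text{or}\quad|\sigma(w)|<|\sigma(ws)|. \tag{7}$$

Suppose $\sigma(s)=1$, and let $t$ be the other generator. The word $tst$ is reduced, since $n_X\ge3$. So (7) gives $|\sigma(t)|\le|\sigma(tst)|=0$. Then $\sigma$ is trivial, which is impossible.

Thus the inequality in (7) always holds. Applying it along a reduced word for $w_0$ gives $n_X\le n_Y$. Exchanging the roles of the two lattices gives $n_X=n_Y$. Every element of $W_X$ is a prefix of a reduced word for $w_0$, so $\sigma$ preserves length. It is therefore an isomorphism taking generators to generators. ∎

By (3), for almost every $(\omega,v)$, the map $\varphi$ sends almost every pair of chambers at $v$ to two distinct chambers sharing a vertex of a fixed type. So there is a vertex $\varphi v$ of $\partial Y$, depending measurably and equivariantly on $(\omega,v)$, such that $\varphi$ restricts to an almost everywhere defined map
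$$\varphi_v:\partial T_v\to\partial T_{\varphi v}\qquad\text{with }(\varphi_v)_*\nu_v\text{ non-atomic}.$$
For almost every apartment $A$, the map $\varphi$ is an isomorphism from the cycle $\partial A$ onto the boundary of an apartment $A'$ of $Y$. Using (3) again, for almost every opposite pair $(v,v')$,
$$\varphi_{v'}\circ[v,v']=[\varphi v,\varphi v']\circ\varphi_v\qquad\nu_v\text{-a.e.} \tag{8}$$

## 6. Panel trees and similarities

A *similarity* is a map that multiplies all distances by a positive constant. It need not be onto.

We use the following consequence of [BM, Lemma 3.1.1]. Let $T$ be a locally finite tree with valencies at least three, and let $P\le\operatorname{Aut}(T)$ be closed and 2-transitive on $\partial T$. Then each vertex stabilizer $P_x$ is transitive on $\partial T$ and 2-transitive on the neighbours of $x$.

**Lemma 6.1.** *Let $T,T'$ be locally finite trees with valencies at least three, and let $\eta$ be a visual measure on $\partial T$. Let $f:\partial T\to\partial T'$ be measurable, with $f_*\eta$ non-atomic. Then*
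$$P=\{g\in\operatorname{Aut}(T):\ f\circ g=g'\circ f\text{ a.e. for some }g'\in\operatorname{Aut}(T'')\}$$
*is a closed subgroup, where $T''\subset T'$ is the convex hull of the support of $f_*\eta$. If $P$ is 2-transitive on $\partial T$, then $f$ agrees almost everywhere with the boundary map of a unique similarity $T\to T'$.*

*Proof.* The element $g'$ is determined by $g$, and $g\mapsto g'$ is a homomorphism. Suppose $g_j\in P$ and $g_j\to g$. Then $fg_j\to fg$ in measure, so the measures $g'_jf_*\eta$ converge to the non-atomic measure $(fg)_*\eta$.

An unbounded sequence of tree automorphisms has a subsequence that converges to a constant on all ends but one. Along it, the images of a non-atomic measure converge to a Dirac mass. So $(g'_j)$ is bounded, and each of its limit points $g'$ satisfies $fg=g'f$. Hence $P$ is closed and $g\mapsto g'$ is continuous.

Now let $P$ be 2-transitive. By transitivity we can modify $f$ on a null set so that it is everywhere equivariant [Z2, Proposition B.5]. It is then continuous, with image $\partial T''$. It is injective, because it is nonconstant and $P$ is 2-transitive.

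For a vertex $x\in T$, the compact group $P_x$ fixes a point $F(x)\in T''$. The group $P_x$ is transitive on $\partial T''$, and $T''$ has no leaves. So $P_x$ cannot fix a nontrivial segment pointwise. Thus $F(x)$ is unique and $F$ is equivariant.

Since $P$ is transitive on unoriented edges, $d(Fx,Fy)$ is the same for all adjacent $x,y$. It is positive. Otherwise $P$ would fix a point of $T''$, and would act 2-transitively by isometries on the infinite compact metric space $\partial T''$.

The map sending a neighbour $y$ of $x$ to the direction of $F(y)$ at $F(x)$ is $P_x$-equivariant. By 2-transitivity it is injective or constant. It is not constant, since $P_x$ fixes no nontrivial segment. So the affine extension of $F$ is locally injective, and is therefore a similarity.

The stabilizer of an end $\xi$ fixes only one point of $\partial T''$, namely $f(\xi)$. Hence $F$ has boundary map $f$. It is unique because it sends the centre of each triple of ends to the centre of the image triple. ∎

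**Proposition 6.2.** *For almost every $(\omega,v)$, the map $\varphi_v$ agrees almost everywhere with the boundary map of a similarity $f_v:T_v\to T_{\varphi v}$.*

*Proof.* Let $P$ be the group that Lemma 6.1 associates with $\varphi_v$. Consider loops $v=v_0,v_1,\dots,v_k=v$ in which consecutive vertices are opposite. For typical $(\omega,v)$, equation (8) and Fubini show that the composition of the perspectivities along the loop lies in $P$ for almost every $(v_1,\dots,v_{k-1})$.

These tuples are dense among all admissible ones, because opposition is open and the measures have full support. The composition depends continuously on the tuple. Indeed, the path of length $n$ between opposite vertices with a given first edge is unique, and so varies continuously by compactness.

Since $P$ is closed, it contains the compositions along all loops. By (B5) it is 2-transitive, and Lemma 6.1 applies. ∎

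The description by centres of triples shows that the family $f_v$ is measurable and equivariant.

**Proposition 6.3.** *For almost every $\omega$ and almost every apartment $A$, there is a similarity $F_A$ from $A$ onto $A'$, with ratio depending only on $\omega$, such that*
$$\operatorname{pr}_{\varphi v}\circ F_A=f_v\circ\operatorname{pr}_v\quad\text{on }A,\text{ for every vertex }v\in\partial A. \tag{9}$$

*Proof.* For almost every $A$, each $f_v$ maps the line $\operatorname{pr}_v(A)$ onto the line $\operatorname{pr}_{\varphi v}(A')$. By (B4), each chamber $c$ of $\partial A$ determines a unique affine bijection $F_c:A\to A'$ satisfying (9) for the two vertices of $c$. We show that these $2n$ maps coincide and are similarities.

*Linear parts.* Write $A=A(b,b')$. Let $\beta$ be a Busemann function of the vertex of $\varphi b$ of a fixed type. For each $w$, the functions $\beta\circ F_{b_w}-\beta\circ F_b$ form an equivariant family of affine functions on $A$. They are constant by Lemma 5.1, applied to $X$. Using both types, we see that all the $F_c$ have the same linear part $L$.

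Let $I$ be the linear isometry inducing $\varphi:\partial A\to\partial A'$. For each vertex $v\in\partial A$, the map $L$ sends lines in direction $v$ to lines in direction $\varphi v$. So $I^{-1}L$ has $n\ge3$ distinct eigenlines, and is scalar. Thus the $F_c$ are similarities. Their common ratio is $G$-invariant, so it depends only on $\omega$ by Lemma 4.1.

*Translation parts.* Let $\bar F$ be the average of the $F_c$, and let $z_c$ be the constant vector $F_c-\bar F$. Write $z_c$ in the basis of unit vectors pointing to the two vertices of $\varphi c$, ordered by type. For $c=b$ the coordinates are $G$-invariant, so they depend only on $\omega$. Since $W$ preserves the measure class, the coordinates are the same for every $c$.

Suppose that $c,c'$ meet at $v$. Then $z_{c'}$ is the reflection of $z_c$ in the axis with direction $\varphi v$. So $z_c-z_{c'}$ is perpendicular to this axis. It is also parallel to the axis, because $F_c$ and $F_{c'}$ both satisfy (9) for $v$. Hence $F_c=F_{c'}$. ∎

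## 7. Proof of Theorem A

Fix a typical $\omega$. Call an apartment *good* if the conclusion of Proposition 6.3 holds for it.

**Step 1. Good apartments $A_1,A_2$ that share a half-apartment satisfy $F_{A_1}=F_{A_2}$ on $A_1\cap A_2$.**

Let $v,v'$ be the endpoints of the wall bounding the half-apartment. Let $\{u,v\}$ be the chamber at $v$ in the boundary of the half-apartment. Both $A'_1$ and $A_2'$ have the form $(\text{line})\times\mathbb R$ in $Y(\varphi v,\varphi v')$.

Let $x\in A_1\cap A_2$. By (9), the points $F_{A_1}(x)$ and $F_{A_2}(x)$ have the same projection to $T_{\varphi v}$. So both lie in $A'_1$. They also have the same projection to $T_{\varphi u}$, so they are equal by (B4).

**Step 2. For almost every $(b,b',b'')$, the maps $F_{A(b,b')}$ and $F_{A(b,b'')}$ agree on the intersection of their domains.**

Choose $(b,b')$ with law $\nu\otimes\nu$. Then choose a random gallery $b=c_0,c_1,\dots,c_n$, and put $v_i=c_{i-1}\cap c_i$. By Lemma 3.1 it suffices to treat $b''=c_n$.

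We construct apartments $A_i$ having $c_0,\dots,c_i$ at infinity, starting with $A_0=A(b,b')$. Let $v_i'$ be the vertex of $\partial A_{i-1}$ opposite $v_i$. Let $A_i\subset X(v_i,v_i')$ be the apartment over the line $(c_{i-1},c_i)$ of $T_{v_i}$. It shares with $A_{i-1}$ a half-apartment whose boundary contains $c_0,\dots,c_{i-1}$. In particular $A_n=A(b,b'')$.

In the coordinates (3), passing from $A_{i-1}$ to $A_i$ replaces one of the two ends by a fresh sample from $\nu_{v_i}$. By induction, each $A_i$ has an absolutely continuous law, and so is almost surely good.

Let $x\in A_0\cap A_n$. Since $x\in A_n$, the point $\operatorname{pr}_{v_i}(x)$ lies on the line $(c_{i-1},c_i)$. If also $x\in A_{i-1}\subset X(v_i,v_i')$, it follows that $x\in A_i$. So $x$ lies in every $A_i$, and Step 1 gives $F_{A_0}(x)=F_{A_n}(x)$.

**Step 3. Gluing.**

Let $a$ be an alcove. By Step 2, the function $(b,b')\mapsto F_{A(b,b')}|_a$ on $O_a^+\times O_a^-$ is essentially independent of $b'$. By symmetry it is essentially independent of $b$. So it has an essential value $F_a$.

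Almost every apartment $A$ satisfies $F_A|_a=F_a$ for all of its alcoves $a$. By Lemma 3.2, the apartments containing two given alcoves form a set of positive measure. Therefore the maps $F_a$ fit together into a similarity $F:X\to Y$.

The image of $F$ contains $A(\varphi b,\varphi b')$ for almost every $(b,b')$. By (B3) and the full support of $\varphi_*\nu$, each alcove of $Y$ lies in $A(\varphi b,\varphi b')$ for a set of pairs of positive measure. So $F$ is onto.

In a thick building, the 1-skeleton is the set of points with no neighbourhood homeomorphic to the plane. Hence $F$ maps alcoves onto alcoves, and is a simplicial isomorphism. Put $\Phi(\omega)=F$. This map is measurable and equivariant, since the family $F_A$ is.

**Step 4. Uniqueness.**

Let $\Phi_1,\Phi_2$ be equivariant. By Proposition 4.3, $\Phi_1(\omega)b=\Phi_2(\omega)b$ almost everywhere. By continuity, for almost every $\omega$ the automorphism $\Phi_1(\omega)^{-1}\Phi_2(\omega)$ fixes every chamber at infinity. It therefore preserves every apartment and acts trivially on every panel tree. By (B4) it is the identity.

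Finally, drop the assumption on types. The type-preserving subgroups of $\Gamma$ and $\Lambda$ are normal of finite index, and $\Omega$ is a coupling for them. Let $\Phi$ be the resulting map. For $(\gamma,\lambda)\in\Gamma\times\Lambda$, the map $\omega\mapsto\lambda^{-1}\Phi((\gamma,\lambda)\omega)\gamma$ is also equivariant for these subgroups. By uniqueness it equals $\Phi$. ∎

## 8. Proofs of the corollaries

We follow Furman's method [F1]; see also [BFS].

*Proof of Corollary B.* A lattice on $X$ maps with finite kernel onto a lattice in the locally compact group $\operatorname{Aut}(X)$. So any two lattices on $X$ are measure equivalent. With Theorem A, this proves part 1 and one direction of part 2.

Conversely, let $\Omega$ be a coupling of $\Gamma$ with a countable group $H$. The quotient $(\Omega\times\Omega)/H$ is a coupling of $\Gamma$ with itself. Theorem A gives an $H$-invariant map $\Phi:\Omega\times\Omega\to\operatorname{Aut}(X)$ with
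$$\Phi(\gamma\omega,\gamma'\omega')=\gamma\,\Phi(\omega,\omega')\,\gamma'^{-1}.$$
The space $(\Omega\times(\Gamma\backslash\Omega)\times\Omega)/H$ is also a coupling of $\Gamma$ with itself. Both $\Phi(\omega,\omega')\Phi(\omega',\omega'')$ and $\Phi(\omega,\omega'')$ define equivariant maps on it. By uniqueness they agree.

Fix a typical $\omega''$ and put $\Psi=\Phi(\cdot,\omega'')$. Then $\Phi(\omega,\omega')=\Psi(\omega)\Psi(\omega')^{-1}$ almost everywhere. By $H$-invariance, $\Psi(h\omega)^{-1}\Psi(\omega)$ is essentially a constant $\rho(h)$. So $\rho:H\to\operatorname{Aut}(X)$ is a homomorphism, and
$$\Psi((\gamma,h)\omega)=\gamma\,\Psi(\omega)\,\rho(h)^{-1}. \tag{10}$$

Given an alcove $a$, choose an alcove $a'$ such that $E=\{\omega:\Psi(\omega)a=a'\}$ has positive measure. Each $\Gamma$-orbit meets $E$ in at most $|\Gamma_{a'}|$ points, so $\mu(E)<\infty$. The stabilizer $H_a$ preserves $E$, and $H$ has a fundamental domain. Hence $H_a$ is finite.

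The group $\Gamma\times H$ acts diagonally on $\Omega\times\{\text{alcoves}\}$ in two ways, moving the alcove either by $\rho(h)$ or by $\gamma$. By (10), the measure-preserving bijection $(\omega,a)\mapsto(\omega,\Psi(\omega)a)$ conjugates the first action to the second. Computing both covolumes with functions of the form (4) gives
$$\mu(\Gamma\backslash\Omega)\operatorname{vol}(H\backslash X)=\mu(H\backslash\Omega)\operatorname{vol}(\Gamma\backslash X)<\infty .$$
So $H$ is a lattice on $X$. ∎

*Proof of Corollary C.* Part 1 follows from Corollary B, since a lattice in a discrete group has finite index.

For part 2, a stable orbit equivalence between $\Gamma\curvearrowright Z$ and $H\curvearrowright Z'$ gives an ergodic coupling with $H\backslash\Omega\cong Z$ and $\Gamma\backslash\Omega\cong Z'$ [F2, §3]. Take $\Psi$ and $\rho$ as in (10). The group $\operatorname{Aut}(X)$ is countable. After translating $\Psi$ on the right and conjugating $\rho$, we may therefore assume that $E=\Psi^{-1}(1)$ has positive measure.

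An element $(\gamma,h)$ preserves $E$ if $\gamma=\rho(h)$, and otherwise moves $E$ off itself. The subgroups $H_1=\rho^{-1}(\Gamma)\le H$ and $\Gamma_1=\rho(H_1)\le\Gamma$ have finite index. By ergodicity, $\Omega$ is induced from the action of $H_1$ on $E$ through $h\mapsto(\rho(h),h)$.

Thus $H\curvearrowright Z'$ is induced from $H_1\curvearrowright E$, and $\Gamma\curvearrowright Z$ is induced from $\Gamma_1\curvearrowright E/\ker\rho$. Since $\ker\rho$ is finite, this is a virtual conjugacy. ∎
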